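\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[top=30mm,bottom=35mm,left=30mm,right=30mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\reg}{\mathrm{reg}}
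\newcommand{\pol}{\mathrm{pol}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[An upper bound for multiple $q$-zeta values]{The Bachmann--K\"uhn dimension formula is an upper bound for multiple $q$-zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every weight the graded piece of the space $\mathcal{Z}_q$ of multiple $q$-zeta values has dimension at most the number conjectured by Bachmann and K\"uhn. This is the $q$-analogue of the theorem of Terasoma and Deligne--Goncharov. The modular transformation of multiple $q$-zeta values yields a Lie algebra with one relation for each Eisenstein series and two for each cusp form. The main step is to show, by reduction modulo $2$, that this Lie algebra has cohomological dimension at most two. The reverse inequality remains open, but we show that it would follow from the predicted exponential growth rate alone.
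\end{abstract}

\maketitle

\section{Introduction}

This paper establishes one half of the dimension conjecture for $q$-analogues of multiple zeta values ($q$-MZVs): the conjectured dimensions are upper bounds in all weights.

Put $y(x):=x/(1-x)$ and $y_n:=y(q^n)$. For $\bk=(k_1,\dots,k_r)\in\Z_{\ge0}^r$ with $r=0$ or $k_r>0$, the Schlesinger--Zudilin value and its weight are
\[
\zeta_q(\bk):=\sum_{0<n_1<\dots<n_r}y_{n_1}^{k_1}\cdots y_{n_r}^{k_r}\in\Z[[q]],
\qquad
\wt(\bk):=\sum_{i=1}^r\max(k_i,1).
\]
These series span a $\Q$-algebra $\mathcal{Z}_q$. Let $\Fil_k$ be the span of those of weight at most $k$. This is the weight filtration that is defined in \cite{BK} by means of bi-brackets. We write
\[
\cG_k:=\Fil_k/\Fil_{k-1},\qquad \cG:=\bigoplus_{k\ge0}\cG_k .
\]
Bachmann and K\"uhn \cite[Conjecture~1.3(i)]{BK} conjectured that $\dim_\Q\cG_k=b_k$, where
\[
\sum_{k\ge0}b_kt^k:=\frac{1}{1-t-t^2-t^3+t^6+t^7+t^8+t^9}=1+t+2t^2+4t^3+7t^4+13t^5+23t^6+\cdots .
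\]
This is the counterpart of Zagier's conjecture for multiple zeta values, and it followed a similar conjecture of Okounkov \cite{Ok} for a subalgebra. In \cite{BK} it is proved for $k\le7$, and matching lower bounds are tabulated up to weight $14$. Hirose, Maesaka and Watanabe \cite{HMW} recently showed that the indices without zeros span $\mathcal{Z}_q$, and their formula gives $\dim\cG_k\le2^{k-1}$ for $k\ge1$. For multiple zeta values, the conjectured dimensions are upper bounds by the theorem of Terasoma \cite{Te} and Deligne--Goncharov \cite{DG}. We prove the corresponding statement.

\begin{theorem}\label{thm:main}
For every $k\ge0$, we have $\dim_\Q\cG_k\le b_k$.
\end{theorem}

Together with the computations in \cite{BK}, this gives equality for $k\le14$. The theorem is deduced from an exact formula. Let $\mathsf S_k$ be the space of cusp forms of weight $k$ for $\mathrm{SL}_2(\Z)$.

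\begin{theorem}\label{thm:structure}
There is a graded complex Lie algebra $\fe$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item It has cohomological dimension at most $2$.
\item It has one minimal generator in degree $2$, one in each odd degree, and no others.
\item The number $r_k$ of its minimal relations of degree $k$ satisfies $r_k\ge1+2\dim\mathsf S_k$ for every even $k\ge4$.
\item We have
\[
\sum_{k\ge0}(\dim\cG_k)\,t^k=\frac{1}{(1-t^4)(1-t^6)}\Bigl(1-t^2-\frac{t}{1-t^2}+\sum_{k}r_kt^k\Bigr)^{-1}.
\]
\end{enumerate}
\end{theorem}

The conjecture is therefore equivalent to the absence of further relations in $\fe$, which we do not prove. However, a single further relation would already lower the growth rate. Let $\beta_0=1.766\ldots$ be the reciprocal of the smallest positive pole of $\sum b_kt^k$.

\begin{corollary}\label{cor:dichotomy}
Either $\dim\cG_k=b_k$ for all $k$, or $\limsup_{k\to\infty}(\dim\cG_k)^{1/k}<\beta_0$.
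\end{corollary}

The proof runs as follows. We place the generating series of $q$-MZVs in a pro-unipotent group. Under $\tau\mapsto-1/\tau$, where $q=e^{2\pi i\tau}$, it is multiplied by a cocycle that extends holomorphically to a cut plane. This cocycle generates $\fe$, and a four-term identity for it produces the relations in (iii). Counting relations does not by itself bound dimensions from above, because there may be syzygies among the relations. Part (i), which is the heart of the paper, excludes them. It comes from two congruences among $q$-MZVs, which show that modulo $2$ the relevant group is an extension of two groups of cohomological dimension at most one. Both identities of \cite[Theorem~1.1]{HMW} are used here, and it is essential that their coefficients are integers.

\begin{remark}
A Lie algebra with these generators and relations was predicted in \cite{BK}; see also \cite{BKM}. Related formal Lie algebras and derivations are studied in \cite{BKw,BvI}, and Bachmann and Kanno \cite{BKa} proved that the algebra of multiple Eisenstein series is graded by weight. Our analytic argument is a noncommutative version of the theory of period functions of Lewis and Zagier \cite{LZ}. It uses minimal solutions of difference equations in the sense of Ruijsenaars \cite{Ru}, and a factorization modelled on that of Faddeev's quantum dilogarithm; compare \cite{GW}.
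\end{remark}

\begin{remark}
The idea of reducing modulo $2$ is taken from the proofs of the Deligne--Drinfeld conjecture by OpenAI \cite{OA}, Willwacher \cite{Wi} and Hirose \cite{Hi}. The $2\times2$ matrices in the proof of Proposition~\ref{prop:first} are adapted from the representation in \cite{Wi}, and the finite products there extend the finite sums $\zeta^\dagger_{q,N}$ of \cite{HMW}. Our argument does not give the bound predicted in \cite{Ok} for Okounkov's subalgebra.
\end{remark}

\section{Preliminaries}

We fix an integral structure on $\cG$, introduce the ambient group, and recall two facts on Hopf algebras. In a noncommutative product $\prod_n$, the index increases from left to right.

\subsection{The integral structure}

Let $L_d$ be the $\Z$-span of the $\zeta_q(\bk)$ with all $k_i\ge1$ and $\wt(\bk)\le d$. The harmonic product gives $L_dL_{d'}\subset L_{d+d'}$. Write $[\bk]$ for the class of $\zeta_q(\bk)$ in $\cG_{\wt(\bk)}$. Let $\cG_\Z$ and $\cG_\Z^{\ge2}$ be the subrings of $\cG$ spanned over $\Z$ by the $[\bk]$ with all $k_i\ge1$ and with all $k_i\ge2$, respectively. The Bradley--Zhao value of an index $\bk\in\Z_{\ge1}^r$ with $k_r\ge2$ is
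\[
\zeta_q^{\mathrm{BZ}}(\bk):=\sum_{0<n_1<\dots<n_r}\ \prod_{i=1}^r(1+y_{n_i})y_{n_i}^{k_i-1}.
\]

\begin{lemma}[\cite{HMW}]\label{lem:drop}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every $\zeta_q(\bk)$ lies in $L_{\wt(\bk)}$.
\item Every $\zeta^{\mathrm{BZ}}_q(\bk)$ lies in $L_{\wt(\bk)}$, and its class in $\cG_{\wt(\bk)}$ lies in $\cG^{\ge2}_\Z$.
\end{enumerate}
\end{lemma}

This follows from \cite[Theorem~1.1 and Lemma~2.3]{HMW}. That the expansions there do not raise the weight is stated explicitly in \cite[Theorem~1.5]{vI}.

An integer-valued polynomial of degree at most $j$ in $n_1,\dots,n_r$ is an integral combination of the products $\prod_i\binom{n_i-n_{i-1}-1}{l_i}$ with $\sum l_i\le j$, where $n_0=0$. Hence, for $\bj\in\Z_{\ge0}^r$ and $\bk\in\Z_{\ge1}^r$, Lemma~\ref{lem:drop}(i) gives
\[
\sum_{0<n_1<\dots<n_r}\ \prod_{i=1}^r\binom{n_i-1}{j_i}y_{n_i}^{k_i}\in L_d,\qquad d=\sum_i(j_i+k_i).
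\]
We denote the class of this series in $\cG_d$ by $[\bj;\bk]$. Conjugation of partitions gives the duality
\begin{equation}\label{eq:duality}
\zeta_q(k_1,\dots,k_r)=\zeta_q(\{0\}^{k_r-1},1,\dots,\{0\}^{k_1-1},1)\qquad(k_i\ge1).
\end{equation}

A graded generating series is called \emph{controlled} if its coefficients in degree $d$ lie in $L_d$ for all $d$. Its \emph{top part} is obtained by replacing these coefficients by their classes in $\cG_d$. Taking top parts is multiplicative.

\begin{lemma}\label{lem:product}
Let $A=\prod_{d\ge0}A_d$ be a graded ring with each $A_d$ free of finite rank over $\Z$. Let $T\in1+A_{\ge1}$ and $C_k\in A_{\ge k}$ for $k\ge1$. Then the $q$-adic limit
\[
\Pi:=\lim_{N\to\infty}\Bigl(\prod_{n=1}^N\Bigl(T+\sum_{k\ge1}C_ky_n^k\Bigr)\Bigr)T^{-N}
\]
exists and is controlled. If $X$ is the degree $1$ part of $T$ and $c_k$ is the degree $k$ part of $C_k$, then the top part of $\Pi$ is
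\[
\sum_{r\ge0}\sum_{\bj,\bk}[\bj;\bk]\,(\ad X)^{j_1}(c_{k_1})\cdots(\ad X)^{j_r}(c_{k_r}).
\]
\end{lemma}

\begin{proof}
The expression under the limit equals $\prod_{n=1}^N(1+\sum_kT^{n-1}C_kT^{-n}y_n^k)$, and
\[
T^{n-1}C_kT^{-n}=\sum_{j\ge0}\binom{n-1}{j}(\operatorname{Ad}T-1)^j(C_kT^{-1}).\qedhere
\]
\end{proof}

\subsection{A group of noncommutative series}

Let $Z_1,Z_2,\dots$ be noncommuting letters and let $z$ be a central variable, with $\deg Z_k=k$ and $\deg z=1$. Over a commutative ring $R$, consider series $f=1+\sum_wf_ww$, where $w$ runs over nonempty words and $f_w\in R((z))$. We call $f$ \emph{regular} if all $f_w\in R[[z]]$, and \emph{polar} if all $f_w\in z^{-1}R[z^{-1}]$. By induction on the length of words, $f$ has a unique factorization $f=f^\reg f^\pol$ into a regular and a polar series. The coefficients of the factors are integral polynomials in those of $f$. Put
\[
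Y:=1+\sum_{k\ge1}Z_kz^{-k}.
\]
For regular $g$, let $\alpha_g$ be the substitution that fixes $z$ and satisfies $\alpha_g(Y)=(Yg)^\pol$. Then $\alpha_g(Z_k)-Z_k$ involves only words of length at least $2$ and degree greater than $k$. Define
\[
g\circ h:=g\,\alpha_g(h).
\]
From $Y(g\circ h)=(Yg)^\reg\alpha_g(Yh)$ we get $\alpha_{g\circ h}=\alpha_g\alpha_h$. Hence $\circ$ is associative, and the regular series form a pro-unipotent group scheme $\GG$ over $\Z$. This is a variant of Ihara's group law. The coordinate ring $\cO$ of $\GG$ is the polynomial ring on the coefficients. It is a connected graded Hopf algebra of finite rank in each degree. We write $c\cdot g$ for the result of multiplying the degree $d$ part of $g$ by $c^d$, and $g_0$ for the value of $g$ at $z=0$. Note that
\begin{equation}\label{eq:inner}
g=g_0\quad\Longrightarrow\quad\alpha_g(h)=g^{-1}hg,\qquad g\circ h=hg .
\end{equation}

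The coefficient $\chi_k(g)$ of $Z_kz^0$ is an additive character of $\GG$. The bracket of $\Lie\GG$ is
\[
\{\psi,\varphi\}=\psi\varphi-\varphi\psi+D_\psi\varphi-D_\varphi\psi,
\]
where $D_\psi$ is the derivative of $\alpha_g$ in the direction $\psi$. If $\psi=\sum_j\psi_jz^j$ involves only words of length at least $l$, then
\begin{equation}\label{eq:derivation}
D_\psi Z_k\equiv\sum_{j\ge0}(Z_{k+j}\psi_j-\psi_jZ_{k+j})
\end{equation}
modulo words of length at least $l+2$. In particular, the bracket respects the filtration by length.

Now set $z=1/y(x)$, so that $Y=Y(x)=1+\sum_kZ_ky(x)^k$. For $n\ge1$ we have
\begin{equation}\label{eq:shift}
y(q^nx)=\frac{y_n}{1+z(1+y_n)},\qquad y(q^{-n}x)=-\frac{1+y_n}{1-zy_n}.
\end{equation}
Thus the expansion of $F(x):=\prod_{n\ge1}Y(q^nx)$ in $z$ is controlled, with top part
\begin{equation}\label{eq:Phi}
\Phi=\sum_{r\ge0}\sum_{k_i\ge1}[\bk]\,Z_{k_1}(z)\cdots Z_{k_r}(z)\in\GG(\cG_\Z),
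\qquad
Z_k(z):=\sum_{j=0}^{k-1}\binom{k-1}{j}(-z)^jZ_{k-j}.
\end{equation}
By Lemma~\ref{lem:drop}(i), evaluation at $\Phi$ is a surjection $\cO_\Q\to\cG$. Let $I$ be its kernel, and let $E\subset\GG_\Q$ be the stabilizer of $I$ under left translations. It is a closed subgroup, stable under $g\mapsto c\cdot g$. Since $I$ is homogeneous, it vanishes at the identity, and hence on $E$. So the coordinate ring of $E$ is a quotient of $\cG$.

\subsection{Cohomological dimension}

Let $U$ be a connected graded cocommutative Hopf algebra over a field $K$, of finite dimension in each degree. We write $\cd U$ for the supremum of the $i$ with $\Tor_i^U(K,K)\ne0$. For a graded Lie algebra, $\cd$ refers to the enveloping algebra. For a graded group scheme such as $E$, it refers to the graded dual of the coordinate ring.

\begin{lemma}\label{lem:hopf}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $C$ be a connected graded $U$-module coalgebra such that $u\mapsto u\cdot1$ is injective. Then $C$ is a free $U$-module. In particular, $\cd$ does not increase on passing to a Hopf subalgebra.
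\item If $N$ is a normal Hopf subalgebra of $U$, then $\cd U\le\cd N+\cd(U/\!/N)$.
\end{enumerate}
\end{lemma}

Part (i) is \cite[Theorem~4.4]{MM}. Part (ii) follows from (i) and the spectral sequence of \cite[Chapter~XVI, Theorem~6.1]{CE}.

\section{Proof of the main theorem}

We first prove $\cd E\le2$ by algebraic means. We then use the modular transformation to construct $\fe$ inside $\Lie E_\C$ and to find its generators and relations.

\subsection{Two congruences modulo 2}

\begin{proposition}\label{prop:first}
After setting $Z_1=0$, we have $\Phi\equiv\Phi_0\pmod{2\cG_\Z}$.
\end{proposition}

For example, the coefficient of $Z_2z^2$ in $\Phi$ is $3[4]$, and $[4]=2[2,2]-2[1,3]$.

\begin{proof}
We derive an exact relation over $\Z$ and then evaluate it on $2\times2$ matrices in characteristic $2$.

\emph{Step 1: an exact relation.}
Let $e,p,c$ be noncommuting letters of degree $1$. Put
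\[
C(x):=1+e+c\,y(x),\qquad P(x):=(1+p\,y(x))^{-1},\qquad M_N:=\prod_{0<n<N}P(q^{n-N})C(q^n).
\]
Let $v$ be a central variable. The equations
\begin{equation}\label{eq:refactor}
p'=p+(e+c'v)p-p'(e+cv),\qquad c'=c+(1+v)(c'p-p'c)
\end{equation}
have a unique solution without constant terms in $\Z[v]\langle\langle e,p,c\rangle\rangle$. Its part of degree $d$ has degree less than $d$ in $v$. Let $\sigma_v$ be the substitution $(e,p,c)\mapsto(e,p',c')$. For $v=y(s)$ we have
\[
(1+p'y(x/s))\,C(x)=(1+e+c'y(x))(1+p\,y(x/s)).
\]
Indeed, both sides are bounded at $\infty$ and agree at $0$, and \eqref{eq:refactor} says that their simple poles at $x=s$ and $x=1$ have the same residues. In other words, $\sigma_v(P(x/s)C(x))=C(x)P(x/s)$. Taking $s=q^N$, we obtain
\[
M_{N+1}=\cR(y_N)M_N,\qquad \cR(v)f:=(1-p-pv)^{-1}\sigma_v(f)(1+e+cv).
\]
The coefficient of $v^k$ in $\cR(v)-1$ raises degrees by at least $\max(k,1)$. Let $R_k$ be its component that raises degrees by exactly this amount. Then
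\begin{equation}\label{eq:R}
R_0f=pf+fe+Df,\qquad f+\sum_{k\ge1}v^kR_kf=(1-pv)^{-1}\sigma(f)(1+cv).
\end{equation}
Here $D$ is the derivation with $De=0$, $Dp=[e,p]$, $Dc=[c,p]$, and $\sigma$ is the substitution determined by $\sigma(e)=e$ and
\begin{equation}\label{eq:sigma}
\sigma(p)-p=\sigma(c)-c=v\,(\sigma(c)p-\sigma(p)c).
\end{equation}

Let $\mathcal J$ be the closed span of the words that end in $pe^j$ for some $j\ge0$. In any other word, each $p$ is followed somewhere by a $c$. Since $P(q^{m-N})\equiv(1-p)^{-1}\bmod q^{N-m}$ and $q^n\mid y_n$, it follows that
\[
\cR(y_N)\cdots\cR(y_1)1=M_{N+1}\equiv\prod_{n=1}^N(1-p)^{-1}C(q^n)\pmod{\mathcal J,\ q^{N+1}}.
\]
Apply Lemma~\ref{lem:product} to the right side. Apply it also to the left side, in the opposite ring of operators on series truncated in some high degree. Up to terms that tend to $0$, the coefficients on both sides are polynomials in $N$, so these polynomials agree. Their values at $N=0$ are given by the two limits $\Pi$. Taking top parts, we get
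\begin{equation}\label{eq:exact}
\Xi(e+p,c)\equiv\sum_{r,\bj,\bk}[\bj;\bk]\,R_{j_r,k_r}\cdots R_{j_1,k_1}1\pmod{\mathcal J},
\end{equation}
where $R_{j,k}:=(-\ad R_0)^j(R_k)$ and
\[
\Xi(X,b):=\sum_{r,\bj}[\bj;1,\dots,1]\,(\ad X)^{j_1}(b)\cdots(\ad X)^{j_r}(b).
\]

\emph{Step 2: reduction modulo $2$.}
From now on the coefficients $[\bj;\bk]$ are taken in $\cG_\Z/2\cG_\Z$. Let $\Lambda:=\F_2\langle a,b,u\rangle$ and $\beta:=1+vb$. Define a derivation $\partial$ of $\Lambda$ and an automorphism $\sigma$ of $\Lambda[[v]]$ by
\[
\partial a=0,\quad\partial b=u,\quad\partial u=[a,b];\qquad
\sigma(a)=\beta a\beta^{-1},\quad\sigma(b)=b,\quad\sigma(a+u)=a+u.
\]
Then $\partial^2=\ad a$. Define a homomorphism $\rho$ into $2\times2$ matrices over $\Lambda$ by
\[
\rho(e)=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
\rho(p)=\begin{pmatrix}0&a\\0&0\end{pmatrix},\qquad
\rho(c)=\begin{pmatrix}b&u\\0&b\end{pmatrix}.
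\]
The matrices $\sigma\rho(p)$ and $\sigma\rho(c)$ solve \eqref{eq:sigma}, so $\rho\sigma=\sigma\rho$. The derivation $D+\ad e$ kills $e$ and $p$ and sends $c$ to $[e+p,c]$, and one checks that $\rho([e+p,c])=\partial\rho(c)$. Hence
\[
\rho(R_0f)=\rho(e+p)\rho(f)+\partial\rho(f).
\]

Send $f$ to the first column of $\rho(f)$, taken in $(\Lambda/\Lambda a)^2$. This map kills $\mathcal J$. Put $Bf:=\sigma(f)\beta$, and note that $B(fa)=(Bf)a$. The two operators in \eqref{eq:R} descend to $(\Lambda/\Lambda a)^2$ as
\[
(f,g)\mapsto(ag+\partial f,\ f+\partial g),\qquad(f,g)\mapsto(Bf+vaBg,\ Bg).
\]
The square of the first is $(f,g)\mapsto(fa,ga)=0$. In characteristic $2$ we have $(\ad R_0)^2=\ad(R_0^2)$, so $R_{j,k}$ acts as zero for $j\ge2$. The commutator of the two operators sends $(f,0)$ to $(B'f,0)$, where
\[
B'f:=\partial Bf+B\partial f+v[a,Bf].
\]
The left side of \eqref{eq:exact} is sent to $(\Xi_\Lambda,0)$, where $\Xi_\Lambda:=\sum[\bj;1,\dots,1]\,\partial^{j_1}b\cdots\partial^{j_r}b$.

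Let $\Lambda_0$ be the subalgebra generated by the $\partial^jb$, that is, by the $(\ad a)^jb$ and $(\ad a)^ju$. Then $\Lambda=\Lambda_0\oplus\Lambda a$. Since $\sigma(a)-a\in\Lambda_0[[v]]$, the operators $B$ and $B'$ preserve $\Lambda_0[[v]]$. Therefore \eqref{eq:exact} shows that $\Xi_\Lambda$ is a linear combination of elements obtained from $1$ by applying coefficients of $B$ and $B'$.

\emph{Step 3: an invariant subalgebra.}
Let $\mathfrak i$ be the two-sided ideal generated by $b^2$ and $[b,u]$. It is stable under $\partial$, because $\partial b^2=[b,u]$ and $\partial[b,u]=[a,b^2]$. Moreover
\begin{equation}\label{eq:modi}
\sigma(u)+u=\sigma(a)+a\equiv v[a,b]+v^2bab\pmod{\mathfrak i}.
\end{equation}
The right side commutes with $b$ modulo $\mathfrak i$, so $\mathfrak i$ is stable under $\sigma^{\pm1}$. Put $\mathfrak r:=b\Lambda+\mathfrak i$ and
\[
\mathcal I:=\{f\in\Lambda\mid fb\in\mathfrak r\}=\{f\in\Lambda\mid f\mathfrak r\subset\mathfrak r\}.
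\]
This is a subalgebra containing $b$, $u$ and $[a,b]$. It is stable under $\sigma$ and under every derivation that preserves $\mathfrak r$. Now
\[
B'f=D'(\sigma f)\,\beta+\sigma(f)(vu+v^2[a,b]),\qquad D':=\partial+\sigma\partial\sigma^{-1}+v\ad a .
\]
By \eqref{eq:modi} we have $D'b\equiv v^2bab\pmod{\mathfrak i}$, so $D'$ preserves $\mathfrak r$. Hence the coefficients of $B$ and $B'$ preserve $\mathcal I$, and $\Xi_\Lambda b\in\mathfrak r$.

Finally substitute $a=X^2$ and $u=[X,b]$. Then $\partial$ becomes $\ad X$, and $\Xi_\Lambda$ becomes $\Xi(X,b)$. The right ideal $\mathfrak r$ is mapped into the span $\mathfrak r'$ of the words in $X,b$ that begin with $b$ or contain $b^2$. Thus $\Xi(X,b)b\in\mathfrak r'$, which means that modulo $\mathfrak r'$ the series $\Xi(X,b)$ contains no word ending in $X$. By Lemma~\ref{lem:product} with $T=1+X$, and by \eqref{eq:duality}, the coefficient of $X^{k_r-1}b\cdots X^{k_1-1}b$ in $\Xi(X,b)$ is $[k_1,\dots,k_r]$. So
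\[
\Xi(X,b)\equiv\sum_{r\ge0}\sum_{k_i\ge2}[\bk]\,X^{k_r-1}b\cdots X^{k_1-1}b\pmod{\mathfrak r'}.
\]
Both $\Xi(X,b)$ and $\mathfrak r'$ are invariant under $X\mapsto X-z$. Under the correspondence $X^{k-1}b\leftrightarrow Z_k$, this substitution becomes $Z_k\mapsto Z_k(z)$, and reduction modulo $\mathfrak r'$ becomes $Z_1\mapsto0$. In view of \eqref{eq:Phi}, this is the assertion.
\end{proof}

\begin{proposition}\label{prop:second}
All coefficients of $\Phi\Phi_0^{-1}$ lie in $\cG_\Z^{\ge2}+2\cG_\Z$.
\end{proposition}

\begin{proof}
We regard $q$ as a complex number with $0<|q|<1$. Put $T:=Y(\infty)=1+\sum_k(-1)^kZ_k$ and
\[
Q_N(x):=Y(q^{-N}x)\cdots Y(q^{-1}x),\qquad F^-(x):=\lim_{N\to\infty}T^{-N}Q_N(x),\qquad\Theta:=F^-YF.
\]
By \eqref{eq:shift} and Lemma~\ref{lem:product} for the opposite ring, the expansion of $F^-$ in $z$ is controlled. Let $\Phi^-$ be its top part, and put $\Delta^-:=(\Phi_0^-)^{-1}\Phi^-$ and $\Delta^+:=\Phi\Phi_0^{-1}$.

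We first show that $\Delta^-$ has coefficients in $\cG_\Z^{\ge2}$. The polynomials $(1+y)y^{k-1}$ with $k\ge1$ form a basis of the ideal $(1+y)\Z[y]$, and those with $k\ge2$ form a basis of $y(1+y)\Z[y]$. By \eqref{eq:shift} and the harmonic product, the coefficients of degree $d$ in $Q_N(x)^{\pm1}$ are integral combinations of the finite sums
\[
\sum_{0<n_1<\dots<n_r\le N}\ \prod_i(1+y_{n_i})y_{n_i}^{k_i-1}\qquad\Bigl(k_i\ge1,\ \sum k_i\le d\Bigr).
\]
By telescoping,
\[
F^-(1)^{-1}F^-(x)=1+\sum_{N\ge1}Q_{N-1}(1)^{-1}\,Y(q^{-N})^{-1}\bigl(Y(q^{-N}x)-Y(q^{-N})\bigr)\,Q_{N-1}(x).
\]
The coefficients of $Y(q^{-N}x)-Y(q^{-N})$ are divisible by $y_N(1+y_N)$. Hence each coefficient of degree $d>0$ in this series is an integral combination of values $\zeta_q^{\mathrm{BZ}}(\bk)$ with $k_r\ge2$ and weight at most $d$. The claim follows from Lemma~\ref{lem:drop}(ii).

Next, $\Theta$ is meromorphic on $\C^\times$ with poles in $q^\Z$, and $T\Theta(qx)=\Theta(x)$. Write its principal part at $x=1$ as $\varpi(x)=\sum_{k\ge1}\varpi_ky(x)^k$. Then
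\[
\Theta(x)=\text{const}+\sum_{n\ge0}T^n\varpi(q^nx)+\sum_{n\ge1}T^{-n}\bigl(\varpi(q^{-n}x)-\varpi(\infty)\bigr).
\]
Indeed, subtracting the two sums from $\Theta$ leaves a function $f$ that is holomorphic on $\C^\times$ and for which $Tf(qx)-f(x)$ is constant. As $q^mT-1$ is invertible for $m\ne0$, the Laurent series of $f$ is constant. Thus, for $j\ge1$, the coefficient of $z^j$ in $\Theta$ is $\sum_{i,k}\kappa_{ijk}(T-1)^i\varpi_k$, where $\kappa_{ijk}$ is the coefficient of $z^j$ in
\[
\sum_{n\ge1}\Bigl(\binom ni\,y(q^nx)^k+\binom{-n}{i}\,y(q^{-n}x)^k\Bigr).
\]
By \eqref{eq:shift}, the coefficients of $z^j$ in $y(q^{\pm n}x)^k$ are polynomials in $y_n$ of degree $j+k$ without constant term, and their leading coefficients agree up to sign. So the two halves of $\kappa_{ijk}$ lie in $L_{i+j+k}$, and their classes in $\cG_{i+j+k}$ agree up to sign. The class of $\kappa_{ijk}$ therefore lies in $2\cG_\Z$.

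It follows that modulo $2$ the top part $\Phi^-Y\Phi$ of $\Theta$ contains no positive power of $z$. The same is then true of $\Delta^-Y\Delta^+$. Since $\Delta^+-1$ contains only positive powers of $z$, this expresses the coefficient of each word in $\Delta^+$, modulo $2$, as a polynomial in the coefficients of $\Delta^-$ and in those of shorter words in $\Delta^+$. Induction on the length completes the proof.
\end{proof}

\begin{theorem}\label{thm:cd}
We have $\cd E\le2$. Consequently every graded Lie subalgebra of $\Lie E_\C$ has cohomological dimension at most $2$.
\end{theorem}

\begin{proof}
Let $\mathcal H$ be the image of $\cO$ in the coordinate ring of $E$. It is a graded Hopf algebra over $\Z$, free of finite rank in each degree, and it is a quotient ring of $\cG_\Z$. Put $\bar E:=\operatorname{Spec}(\mathcal H/2\mathcal H)\subset\GG_{\F_2}$. Every point of $\bar E$, with values in any $\F_2$-algebra, is a specialization of $\Phi$ modulo $2$.

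For $m=1,2$, let $\Gamma_m$ be the group scheme over $\F_2$ of series in the letters $Z_k$, $k\ge m$, whose coefficients satisfy the harmonic product formula, with the law $(g,h)\mapsto hg$. The graded dual of its coordinate ring is a free associative algebra. By Lemma~\ref{lem:hopf}(i), every closed graded subgroup of $\Gamma_m$ has $\cd\le1$.

For $g\in\bar E$, let $\pi(g)$ be obtained by setting $Z_1=0$. It does not depend on $z$, by Proposition~\ref{prop:first}, so $\pi(g)\in\Gamma_2$. Setting $Z_1=0$ commutes with the factorization $f=f^\reg f^\pol$. As in \eqref{eq:inner}, we get $\pi(g\circ h)=\pi(h)\pi(g)$. Thus $\pi\colon\bar E\to\Gamma_2$ is a homomorphism.

If $\pi(g)=1$, then the specialization that defines $g$ kills $\cG_\Z^{\ge2}$ in positive degree, so $g=g_0$ by Proposition~\ref{prop:second}. By \eqref{eq:inner}, the kernel of $\pi$ is a closed subgroup of $\Gamma_1$. Lemma~\ref{lem:hopf}(ii) now gives $\cd\bar E\le2$.

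In each degree, the bar complex of the dual of $\mathcal H$ is a complex of finitely generated free abelian groups. Its homology over $\Q$ vanishes wherever its homology over $\F_2$ does, so $\cd E\le2$. The last assertion follows from Lemma~\ref{lem:hopf}(i).
\end{proof}

\subsection{The modular transformation}

From now on $z$ is an additive complex variable, and meromorphic functions of $z$ are identified with their Laurent expansions at $0$. Put $\eta:=-Z_1$, which spans $\Lie\GG_\C$ in degree $1$, and $\tau^\eta:=\exp(\eta\log\tau)$. We write $f(\tau)\approx g(\tau)$ if each coefficient of $f-g$ is $O(|\tau|^{-\epsilon})$ for some $\epsilon>0$ as $\tau\to\infty$ in $\re\tau\ge0$. Multiplication by $\tau^{\pm\eta}$ preserves this relation, since the coefficients of $\tau^{\pm\eta}$ are polynomials in $\log\tau$. Inverses of points of $\GG$ are taken with respect to $\circ$.

\begin{proposition}\label{prop:modular}
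There is a holomorphic function $G(\lambda,\mu)\in\GG(\C)$, defined for $\mu/\lambda\in\C\setminus\R$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $G(c\lambda,c\mu)=c^{-1}\cdot G(\lambda,\mu)$ and $G(\lambda,\mu+\lambda)=G(\lambda,\mu)$.
\item Let $\im\tau>0$ and $q=e^{2\pi i\tau}$. If $\phi\in\cO_\C$ has degree $d$, then $\phi(G(1,\tau))$ lies in $\Fil_d\otimes\C$ and has class $(-2\pi i)^d\phi(\Phi)$. Moreover, $\chi_k(G(1,\tau))$ is nonconstant for every $k\ge1$.
\item $W(\lambda,\mu):=G(\lambda,\mu)\circ G(\mu,-\lambda)^{-1}$ extends holomorphically to $\mu/\lambda\in\C\setminus(-\infty,0]$.
\item $W(1,\tau)\approx\tau^{-\eta}$ and $W(\tau,1)\approx\tau^{-\eta}\circ\Sigma$ for some $\Sigma\in\GG(\C)$.
\end{enumerate}
\end{proposition}

Properties (i) and (iii) imply
\begin{gather}
W(\lambda,\mu)=W(\lambda,\lambda+\mu)\circ W(\lambda+\mu,\mu)\qquad(\mu/\lambda\notin(-\infty,0]),\label{eq:three}\\
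W(1,\tau)\circ W(\tau,-1)\circ W(-1,-\tau)\circ W(-\tau,1)=1\qquad(\tau\notin\R).\label{eq:four}
\end{gather}

\begin{proof}
\emph{Step 1: construction.}
Put $\psi_\lambda(z):=-\frac{2\pi i}{\lambda}\,y(e^{2\pi iz/\lambda})=z^{-1}+O(1)$. The polynomials in $\psi_\lambda$ without constant term correspond bijectively to their principal parts at $0$. By induction on words, there is a unique series with such coefficients and with a prescribed polar factor. Let $\Psi_\lambda$ be the one with $\Psi_\lambda^\pol=Y$. For $\mu/\lambda\notin\R$, put
\[
\cF_{\lambda,\mu}(z):=
\begin{cases}
\prod_{n\ge1}\Psi_\lambda(z+n\mu)&\text{if }\im(\mu/\lambda)>0,\\[2pt]
\prod_{n\ge0}\Psi_\lambda(z-n\mu)^{-1}&\text{if }\im(\mu/\lambda)<0.
\end{cases}
\]
This is the unique $\lambda$-periodic meromorphic solution of $\cF(z-\mu)=\Psi_\lambda(z)\cF(z)$ that tends to $1$ as $\im(z/\lambda)\to+\infty$. We set $G(\lambda,\mu):=\cF_{\lambda,\mu}^\reg$ for the moment, and adjust it in Step 3. Property (i) is clear.

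We have $\Psi_1=1+\sum_kZ_k'\psi_1^k$, where $Z_k'-Z_k$ involves only words of degree greater than $k$. Since $\psi_1'=-\psi_1^2+2\pi i\psi_1$, the coefficient of $z^j$ in $\psi_1(z+n\tau)$ is a polynomial in $\psi_1(n\tau)=-2\pi iy_n$ without constant term and with leading term $(-1)^j\psi_1(n\tau)^{j+1}$. Comparison with \eqref{eq:shift} gives the first part of (ii). The coefficient of $Z_k$ in $\Psi_1$ is $(-1)^{k-1}\psi_1^{(k-1)}/(k-1)!$, so $\chi_k(G(1,\tau))$ is a nonzero multiple of $\sum_{m,n\ge1}m^{k-1}q^{mn}$.

\emph{Step 2: holomorphic extension.}
Let $\re\lambda>0$ and $\re\mu>0$. Call a function on a vertical strip \emph{tame} if it decays exponentially as $\im z\to+\infty$ and grows at most polynomially as $\im z\to-\infty$, locally uniformly in $\re z$, $\lambda$ and $\mu$. The functions $\psi_\lambda$ and $\psi_\mu$ are tame. If $h$ is tame and holomorphic on $0<\re z<\re\lambda$, put
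\[
f(z):=\frac1{2\pi i}\int_{c-i\infty}^{c+i\infty}h(s)\psi_\mu(z-s)\,ds\qquad(0<c<\re\lambda,\quad c<\re z<c+\re\mu).
\]
This defines a tame function on $0<\re z<\re(\lambda+\mu)$, holomorphic in $z$ and in the parameters. The residue theorem gives $f(z)-f(z+\mu)=h(z)$, and $f$ is the only tame holomorphic solution on this strip. By induction on words, we obtain a series $S(z)$, with $S-1$ tame and holomorphic on the same strip, such that
\[
S(z)=\Psi_\lambda(z)S(z+\mu).
\]
This equation continues $S$ meromorphically to $\C$. Put $W:=S(z+\mu)$. It is regular at $z=0$ and holomorphic in $(\lambda,\mu)$.

The function
\[
\widetilde\Psi(z):=S(z+\lambda)^{-1}S(z)=S(z+\lambda)^{-1}\Psi_\lambda(z)S(z+\mu)
\]
is $\mu$-periodic, because $\Psi_\lambda$ is $\lambda$-periodic. The two expressions show that its only pole in $0\le\re z<\re\mu$ is $z=0$. As $\widetilde\Psi-1$ is tame, its coefficients are polynomials in $\psi_\mu$ without constant term. Its polar factor is $(YW)^\pol=\alpha_W(Y)$. Therefore $\widetilde\Psi=\alpha_W(\Psi_\mu)$.

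Suppose that $\mu/\lambda\notin\R$, and put $\cF(z):=S(z+\mu)^{-1}\cF_{\lambda,\mu}(z)$. This function is $\mu$-periodic and satisfies $\cF(z+\lambda)=\widetilde\Psi(z)\cF(z)$. It tends to $1$ at the top of every vertical strip, and hence as $\im(z/\mu)\to+\infty$. By uniqueness, $\cF=\alpha_W(\cF_{\mu,-\lambda})$, that is,
\[
\cF_{\lambda,\mu}=W\,\alpha_W(\cF_{\mu,-\lambda}).
\]
Taking regular factors gives $G(\lambda,\mu)=W\circ G(\mu,-\lambda)$. With homogeneity, this proves (iii). For $\lambda=\mu=1$ the coefficient of $Z_1$ in $S$ is $(1-z)\psi_1(z)$, so the degree $1$ part of $W(1,1)$ is $\eta$.

\emph{Step 3: asymptotics.}
By homogeneity, $W(\tau+1,\tau)=\exp(\eta/\tau)+O(|\tau|^{-2})$. Hence
\[
h(\tau):=(\tau+1)^{-\eta}\circ W(\tau+1,\tau)\circ\tau^\eta=1+O(|\tau|^{-3/2})\qquad(\re\tau\ge0,\ |\tau|\ge1).
\]
So $h_\infty(\tau):=\cdots\circ h(\tau+1)\circ h(\tau)$ converges, and $h_\infty\approx1$. By \eqref{eq:three}, the function
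\[
\Sigma_+:=W(1,\tau)\circ\tau^\eta\circ h_\infty(\tau)^{-1}
\]
is holomorphic and $1$-periodic. On each half-plane $\pm\im\tau>0$, the coefficients of $G(1,\tau)$ are elements of $\mathcal Z_q\otimes\C$ evaluated at $q=e^{\pm2\pi i\tau}$. Their Fourier coefficients grow polynomially, so they are bounded by a power of $1+|\im\tau|^{-1}$. Thus $W(1,\tau)$, and with it $\Sigma_+$, grows at most polynomially on $1\le\re\tau\le2$. It follows that $\Sigma_+$ is constant, and $W(1,\tau)\approx\Sigma_+\circ\tau^{-\eta}$. The same argument, applied to $W(\tau,1)=W(\tau,\tau+1)\circ W(\tau+1,1)$, gives $W(\tau,1)\approx\tau^{-\eta}\circ\Sigma_-$ for a constant $\Sigma_-$.

Now replace $G(\lambda,\mu)$ by $(\lambda^{-1}\cdot\Sigma_+)^{-1}\circ G(\lambda,\mu)$. This preserves (i)--(iii) and gives (iv) with $\Sigma=\Sigma_-\circ\Sigma_+$.
\end{proof}

\begin{proposition}\label{prop:ideal}
The ideal $I_\C$ consists exactly of the polynomials that vanish at $G(1,\tau)$ for all $\tau$ with $\im\tau>0$. The elements $W(\lambda,\mu)$, $\Sigma$ and $\exp(c\eta)$, $c\in\C$, belong to $E(\C)$.
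\end{proposition}

\begin{proof}
We need the following observation. Let $w_1,\dots,w_m$ be holomorphic and polynomially bounded on $\re\tau\ge1$, and let $f_1,\dots,f_m$ be linearly independent power series that converge in the unit disc. If $\sum_jw_j(\tau)f_j(e^{2\pi i\tau})=0$, then all $w_j$ vanish. To see this, we may assume that the orders of vanishing of the $f_j$ at $0$ are strictly increasing. The first nonzero $w_j$ then decays exponentially along $1+i\R_{>0}$. This is impossible, since a nonzero bounded holomorphic function $w$ on the half-plane satisfies $\int_\R\log|w(1+is)|(1+s^2)^{-1}ds>-\infty$, and $w_j$ becomes bounded after division by a power of $\tau$.

Let $I'$ be the vanishing ideal in the statement, and let $\phi\in I'$. Consider the polynomial
\[
\phi_\tau(g):=\phi\bigl(\tau\cdot(W(1,\tau)^{-1}\circ g)\bigr).
\]
Its coefficients are polynomially bounded on $\re\tau\ge1$, and $\phi_\tau(G(1,\tau))=\phi(G(1,-1/\tau))=0$. Expanding $\phi_\tau$ in a basis of $\cO_\C/I'$ and using the observation, we find that $\phi_\tau\in I'$.

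Let $\phi_d$ be the component of highest degree of $\phi$. Divide $\phi_\tau$ by $\tau^d$ and let $\tau\to+\infty$. By Proposition~\ref{prop:modular}(iv), the class of $\phi_d(\tau^\eta\circ g)$ modulo $I'$ tends to $0$. This class is a polynomial in $\log\tau$, so $\phi_d(\exp(c\eta)\circ g)\in I'$ for all $c$. In particular $I'$ is homogeneous.

By Proposition~\ref{prop:modular}(ii), evaluation at $G(1,\tau)$ maps the polynomials of degree at most $d$ onto $\Fil_d\otimes\C$. Hence $I_\C$ is spanned by the highest components of the elements of $I'$, and so $I_\C=I'$. We have shown that $\exp(c\eta)$ and $W(1,\tau)^{-1}$, for $\re\tau\ge1$, stabilize this ideal. The remaining assertions follow by homogeneity, analytic continuation and passage to the limit.
\end{proof}

\subsection{Generators and relations}

Put $\bar\Sigma:=(-1)\cdot\Sigma$. Letting $\tau\to\pm i\infty$ in \eqref{eq:four}, we obtain
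\[
\exp(\mp\pi i\eta)\circ\bar\Sigma\circ\exp(\pm\pi i\eta)\circ\Sigma=1
\]
for both choices of sign. Hence $\exp(2\pi i\eta)$ commutes with $\bar\Sigma$. Since $\GG$ is pro-unipotent, so does every $\exp(c\eta)$, and therefore $\bar\Sigma=\Sigma^{-1}$. Thus
\begin{equation}\label{eq:eisenstein}
\log\Sigma=\sum_{a\text{ odd}}\xi_a,\qquad\deg\xi_a=a,\qquad\{\eta,\xi_a\}=0 .
\end{equation}

\begin{lemma}\label{lem:unique}
Let $w\colon\R_{>0}^2\to\C$ be continuous and homogeneous of degree $-d$, where $d\ge2$. Suppose that
\[
w(\lambda,\mu)=w(\lambda,\lambda+\mu)+w(\lambda+\mu,\mu),
\]
and that $w(1,s)$ and $w(s,1)$ tend to $0$ as $s\to\infty$. Then $w=0$ if $d>2$, and $\lambda\mu\,w(\lambda,\mu)$ is constant if $d=2$.
\end{lemma}

\begin{proof}
We may assume that $w$ is real. The function $h:=\lambda\mu\min(\lambda,\mu)^{d-2}w$ depends only on $\mu/\lambda$. For $\lambda\le\mu$, put $\mu_n:=\mu+n\lambda$. Iterating the equation gives
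\[
h(\lambda,\mu)=\sum_{n\ge0}\frac{\lambda\mu}{\mu_n\mu_{n+1}}\Bigl(\frac{\lambda}{\mu_n}\Bigr)^{d-2}h(\mu_{n+1},\mu_n),
\]
and there is a symmetric formula for $\lambda\ge\mu$. The ratios on the right lie in $[1/2,2]$ and tend to $1$. If $d>2$, the weights have sum less than $1$, so the maximum of $|h|$ on $[1/2,2]$ is $0$, and $h=0$. If $d=2$, the weights have sum $1$. Then the maximum and the minimum of $h$ on $[1/2,2]$ are both attained along sequences tending to $1$, so $h$ is constant.
\end{proof}

The degree $2$ part of $\log W$ satisfies the hypotheses of the lemma, by \eqref{eq:three}, \eqref{eq:eisenstein} and Proposition~\ref{prop:modular}(iv). So it equals $\delta/(\lambda\mu)$ for some $\delta$ of degree $2$. We define $\fe$ to be the graded Lie algebra generated by
\begin{equation}\label{eq:generators}
\eta,\quad\delta,\quad\xi_3,\ \xi_5,\ \xi_7,\ \dots .
\end{equation}
By Proposition~\ref{prop:ideal}, it is contained in $\Lie E_\C$, and so it acts on $\cG_\C$.

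\begin{proposition}\label{prop:generators}
\begin{enumerate}[label=\textup{(\roman*)}]
\item All homogeneous components of $\log W(\lambda,\mu)$ lie in $\fe$.
\item The ring of $\fe$-invariants in $\cG_\C$ is isomorphic to the graded ring of modular forms for $\mathrm{SL}_2(\Z)$.
\item The generators \eqref{eq:generators} are minimal. For odd $a\ge3$, the element $\{\xi_a,\delta\}$ is not a combination of brackets of three or more generators.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) This is clear in degrees $1$ and $2$. Suppose that it holds in degrees less than $d$, where $d\ge3$. By the Baker--Campbell--Hausdorff formula, the degree $d$ part of $\log W$, taken modulo $\fe$, satisfies the hypotheses of Lemma~\ref{lem:unique}. So it vanishes for $\lambda,\mu>0$, and hence everywhere.

(ii) Let $\phi\in\cO_\C$ represent an invariant of degree $k$. By (i), we have $\phi(G(1,\tau))=\phi(G(\tau,-1))$, so $\phi(G(1,\tau))$ is a modular form of weight $k$. This ring homomorphism is injective by Proposition~\ref{prop:ideal}. The characters $\chi_4$ and $\chi_6$ vanish on $\fe$, which has no generators in degrees $4$ and $6$. So they are invariant, and they give nonzero modular forms of weights $4$ and $6$. This proves surjectivity.

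(iii) There is no nonzero modular form of weight $k$ if $k=2$ or $k$ is odd. For these $k$, the character $\chi_k$ therefore does not vanish on $\fe$. It vanishes on commutators, so it is nonzero on the generator of degree $k$. This proves minimality.

Since $I$ vanishes on $E$, formula \eqref{eq:Phi} shows that the part of length $1$ of this generator is a nonzero multiple of $Z_k(z)$. By \eqref{eq:derivation}, the part of length $2$ of $\{Z_a(z),Z_2(z)\}$ at $z=0$ is
\[
[Z_{a+1},Z_1]+\sum_{j=0}^{a-1}(-1)^j\binom{a-1}{j}[Z_{2+j},Z_{a-j}].
\]
The coefficient of $Z_2Z_a$ here is $1+(a-1)\ne0$. Brackets of three or more generators involve only words of length at least $3$.
\end{proof}

\begin{proposition}\label{prop:relations}
For every even $k\ge4$, the Lie algebra $\fe$ has at least $1+2\dim\mathsf S_k$ minimal relations of degree $k$.
\end{proposition}

\begin{proof}
Let $V$ be the span of \eqref{eq:generators}, and write $U(\fe)=\mathbb T/J$, where $\mathbb T$ is the tensor algebra of $V$. The space of minimal relations is $J/(VJ+JV)$. In this proof $a$ and $b$ denote odd integers that are at least $3$. By Proposition~\ref{prop:generators}(iii), no element of $J$ involves a single generator, $\xi_a\delta$ or $\delta\xi_a$; here we use that $\{\xi_a,\delta\}$ is, up to sign, the only bracket of two generators in degree $a+2$. Hence the coefficients of
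\[
\eta\xi_{k-1}\qquad\text{and}\qquad\xi_a\delta^j\xi_b\quad(j\in\{0,1\},\ a+b+2j=k)
\]
are linear forms on $J/(VJ+JV)$. The relation $[\eta,\xi_{k-1}]$ from \eqref{eq:eisenstein} is detected by the first form and by no other. So it suffices to show that the remaining forms have rank at least $2\dim\mathsf S_k$ on $J+(\eta)$.

\emph{Step 1: a product formula.}
For $\nu=n\lambda+m\mu$ and $\nu'=n'\lambda+m'\mu$, put $\det(\nu,\nu'):=nm'-mn'$ and $\theta(\nu):=m/(\lambda\nu)$. Then
\begin{equation}\label{eq:theta}
\theta(\nu')-\theta(\nu)=\frac{\det(\nu,\nu')}{\nu\nu'}.
\end{equation}
In the completion of $\mathbb T$, define
\[
\Omega(\nu):=e^{\theta(\nu)\delta}\exp\Bigl(\sum_a\nu^{-a}\xi_a\Bigr)e^{-\theta(\nu)\delta},\qquad
\widetilde W(\lambda,\mu):=e^{-\theta(\lambda)\delta}\Bigl(\prod_\nu\Omega(\nu)\Bigr)e^{\theta(\mu)\delta}.
\]
The product runs over coprime pairs with $n\ge0$ and $m>0$, in order of increasing $m/n$. It converges absolutely for $\mu/\lambda\notin(-\infty,0]$, because $\theta$ is bounded and $a\ge3$. The expression is unchanged if a constant is added to $\theta$. By \eqref{eq:theta}, an oriented change of basis has exactly this effect. Hence $\widetilde W$ satisfies \eqref{eq:three}. Moreover $\widetilde W(1,s)\to1$ and $\widetilde W(s,1)\to\exp(\sum_a\xi_a)$ as $s\to+\infty$.

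By Proposition~\ref{prop:generators}(i), we may compare $W$ and $\widetilde W$ in the completion of $U(\fe)/(\eta)$. They agree in degrees at most $2$, and they have the same limits. By Lemma~\ref{lem:unique} and induction on the degree, they are equal. Now \eqref{eq:four} shows that
\[
\prod_{\nu}\Omega(\nu)\equiv1\pmod{J+(\eta)}\qquad(\tau\in\C\setminus\R),
\]
where $(\lambda,\mu)=(1,\tau)$ and $\nu$ runs once around all primitive vectors of $\Z+\Z\tau$, ending with $\nu=1$. Let $c_{a,b,j}(\tau)$ be the coefficient of $\xi_a\delta^j\xi_b$ in this product. We must show that these functions on $\C\setminus\R$ span a space of dimension at least $2\dim\mathsf S_k$.

\emph{Step 2: the coefficients.}
Let $H$ be the first half of the list of primitive vectors, so that the second half is $-H$. We have $\theta(-\nu)=\theta(\nu)$, and $a,b$ are odd. Using \eqref{eq:theta}, we find
\[
c_{a,b,j}(\tau)=\sum_{\nu,\nu'\in H}\frac{\operatorname{sgn}\det(\nu,\nu')\,\det(\nu,\nu')^j}{\nu^{a+j}\nu'^{\,b+j}}
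=\frac{1}{2\zeta(a)\zeta(b)}\sum_{\substack{\nu,\nu'\in\Z+\Z\tau\\ \det(\nu,\nu')>0}}\frac{\det(\nu,\nu')^j}{\nu^{a+j}\nu'^{\,b+j}}.
\]
These are double Eisenstein series in the sense of \cite{DO}. Since $c_{a,b,j}(-\tau)=(-1)^{j+1}c_{a,b,j}(\tau)$, the spans for $j=0$ and for $j=1$ intersect trivially. So it is enough to prove that, for each $j$, the restrictions of the $c_{a,b,j}$ to the upper half-plane span $\mathsf S_k$. We may assume that $k\ge12$.

For $0<m<k-2$, put
\[
K_m(\tau):=\sum_{\det(\nu,\nu')=1}\nu^{m+1-k}\nu'^{\,-m-1}.
\]
This is a cusp form, and its Petersson product with $f\in\mathsf S_k$ is a nonzero constant times the period $\int_0^\infty f(is)s^m\,ds$ \cite[\S1.2]{KZ}. Sorting the pairs $(\nu,\nu')$ by their determinant gives
\[
2\zeta(a)\zeta(b)\,c_{a,b,j}=\Bigl(\sum_{n\ge1}n^{j+1-k}\,T_n\Bigr)K_{b+j-1},
\]
where $T_n$ is the Hecke operator. The operator in parentheses is invertible, because its eigenvalues $L(f,k-1-j)$ are absolutely convergent Euler products.

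It remains to show that a cusp form $f$ orthogonal to all these $K_{b+j-1}$ is zero. If $j=0$, the even period polynomial of $f$ is a multiple of $X^{k-2}-1$. If $j=1$, the odd period polynomial of $f$ is a multiple of $X^{k-3}+X$; it vanishes at $X=1$ by the three-term relation, so it is zero. In both cases $f=0$, by the Eichler--Shimura theorem \cite[\S1.1]{KZ}.
\end{proof}

\subsection{The Hilbert series}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Parts (i), (ii) and (iii) are Theorem~\ref{thm:cd} and Propositions~\ref{prop:generators}(iii) and~\ref{prop:relations}. The graded dual of $\cG_\C$ is a subcoalgebra of the enveloping algebra of $\Lie\GG_\C$, and it is stable under left multiplication by $U(\fe)$. By Lemma~\ref{lem:hopf}(i), it is a free $U(\fe)$-module. Its space of generators is dual to the ring of invariants, whose Hilbert series is
\[
\mathsf M:=\frac1{(1-t^4)(1-t^6)}
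\]
by Proposition~\ref{prop:generators}(ii). Since $\cd\fe\le2$, the minimal resolution of $\C$ shows that $U(\fe)$ has Hilbert series $1/\mathsf D$, where
\[
\mathsf D:=1-t^2-\frac{t}{1-t^2}+\sum_kr_kt^k .
\]
This proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:dichotomy}]
We compare power series coefficientwise. We have $\sum_k(\dim\mathsf S_k)t^k=t^{12}\mathsf M$. Put
\[
\mathsf D_0:=1-t^2-\frac{t}{1-t^2}+\frac{t^4}{1-t^2}+2t^{12}\mathsf M=\mathsf M\cdot(1-t-t^2-t^3+t^6+t^7+t^8+t^9).
\]
By Theorem~\ref{thm:structure}(iii), we have $\mathsf D\ge\mathsf D_0$. The series $1/\mathsf D$ is a Hilbert series, so its coefficients are nonnegative. Hence, for any $\mathsf D'\le\mathsf D$ with constant term $1$,
\begin{equation}\label{eq:compare}
\frac{\mathsf M}{\mathsf D'}=\frac{\mathsf M}{\mathsf D}\sum_{n\ge0}\Bigl(\frac{\mathsf D-\mathsf D'}{\mathsf D}\Bigr)^n\ge\frac{\mathsf M}{\mathsf D}=\sum_{k\ge0}(\dim\cG_k)\,t^k .
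\end{equation}
The case $\mathsf D'=\mathsf D_0$ is Theorem~\ref{thm:main}.

If $\mathsf D=\mathsf D_0$, then $\dim\cG_k=b_k$ for all $k$. Otherwise \eqref{eq:compare} applies to $\mathsf D'=\mathsf D_0+t^m$ for some $m\ge1$. The rational function $\mathsf M/\mathsf D'$ has nonnegative coefficients and no pole in $[0,1/\beta_0]$. By Pringsheim's theorem, its radius of convergence exceeds $1/\beta_0$. This proves the corollary.
\end{proof}

\end{document}
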